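# Almost every nonnegative form of high degree in at most 32 variables is a sum of squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix the number of variables and let the degree tend to infinity. We prove that the fraction of nonnegative forms that are sums of squares, measured by Bombieri–Weyl solid angle, tends to 1 if and only if there are at most 32 variables. With 34 or more variables it tends to 0. For 4 to 32 variables we also find the exact exponent of convergence.

## 1. Introduction

Let $V_d$ be the space of real forms of even degree $d$ in the $n+1$ variables $x_0,\dots,x_n$. Let $\Sigma_d\subset\mathcal P_d\subset V_d$ be the cones of sums of squares and of nonnegative forms. The Bombieri–Weyl inner product makes the monomials $\binom d\alpha^{1/2}x^\alpha$ orthonormal and is $O(n+1)$-invariant. Its standard Gaussian measure $\gamma$ is the Kostlan measure. We study
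$$p_{n,d}=\gamma(\Sigma_d)/\gamma(\mathcal P_d).$$
This is the ratio of the solid angles of the two cones, or the probability that a random nonnegative form is a sum of squares.

**Previous results.** Hilbert [11] proved that $\Sigma_d\ne\mathcal P_d$ except for binary forms, quadratic forms and ternary quartics. Blekherman [3] posed the quantitative problem of comparing the sizes of the cones. He showed that for fixed $d\ge4$ and $n\to\infty$, sums of squares occupy a vanishing part of the section $\{\int_{S^n}f=1\}$ of $\mathcal P_d$. Rojas and Sethuraman [13] and Ergür [7] refined his bounds. As stressed in [13], these results leave open whether sums of squares form a large fraction of the nonnegative forms when the number of variables is small. I know of no earlier determination of the limiting fraction as $d\to\infty$ for any fixed $n\ge2$.

A related line of work fixes a positive polynomial and raises the degree of the certificate. See Reznick [12], Fang and Fawzi [8], and the recent sharp degree bounds in [15, 16]. In our problem the degree cannot be raised, and no positivity margin is given.

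**Theorem 1.** *Fix $n\ge2$ and let $d\to\infty$ through even integers.*

*(a) $1-p_{n,d}\le d^{(n-32)/2+o(1)}$. For ternary forms, $1-p_{2,d}\le d^{-17+o(1)}$.*

*(b) If $n\ge3$, there is $c_n>0$ such that $p_{n,d}\le\big(1+c_nd^{(n-32)/2}\big)^{-1}$ for large $d$.*

*(c) $p_{n,d}\ge\exp(-d^{n/2-1+o(1)})$ and $-\log\gamma(\mathcal P_d)\asymp d^{n/2}$.*

Thus $p_{n,d}\to1$ exactly when $n+1\le32$, and $p_{n,d}\to0$ when $n+1\ge34$. For $3\le n\le32$,
$$1-p_{n,d}=d^{(n-32)/2+o(1)}.$$
In every dimension, $\log\gamma(\Sigma_d)\sim\log\gamma(\mathcal P_d)$. Lebesgue measure on Blekherman's section is a different measure, and no claim is made about it.

**Method.** Ancona [1], following Diatta and Lerario [6] (see also [10]), proves that maximal real hypersurfaces are rare in two steps. He writes a random section as $\sigma^\ell s'$ plus a remainder that is tiny on the real locus, where $\sigma$ has no real zeros and $s'$ has lower degree. He then shows that the remainder is harmless, because a thin tube around the discriminant has small measure.

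We use this scheme with $\sigma=x_0^2+\dots+x_n^2$, conditionally on the rare event $f\ge0$. The new task is to make the low-degree factor $s'$ a sum of squares. We approximate local square roots by polynomials, as in [2]. To construct those square roots we combine the Fefferman–Phong induction [9] with a Chebyshev alternation argument in two variables.

The number 32 comes from the most likely obstruction, a small copy of a positive quartic in three affine variables that is not a sum of squares. A copy of size $r$ costs $r^{4\cdot1+3\cdot3+2\cdot6+1\cdot10}=r^{35}$ and has $r^{-3}$ possible positions. It obstructs when $r\approx d^{-1/2}$ in units of the correlation length, and the sphere contains about $d^{n/2}$ cells of that length.

**Conventions.** Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $n$ and on parameters already fixed. "Bounded" means $O(1)$. We write $\mathbb B(z,r)$ for a complex ball and $\operatorname{ord}$ for the order of vanishing at 0. Holomorphic functions are real at real points, and sign conditions refer to real points. The sphere and $O(n+1)$ carry their invariant probability measures. We put $\mathbf 1=\sigma^{d/2}$.

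Besides standard analysis, we use the following results.

* **(H)** Nonnegative binary forms are sums of squares, and some nonnegative quaternary quartic is not [11]. The cones $\Sigma_d$ are closed.
* **(M)** A real symmetric matrix polynomial in one variable that is positive semidefinite on $\mathbb R$ equals $G^{\mathsf T}G$ for a real rectangular matrix polynomial $G$ [5].
* **(BL)** Conditioning a Gaussian measure on a convex set does not increase $\mathbb E|\ell-\mathbb E\ell|^m$, for $\ell$ linear and $m\ge1$ [4, Theorem 5.1].
* **(S)** For a continuous centred Gaussian field with nonnegative covariance, $\mathbb P(f\ge0\text{ on }\bigcup U_i)\ge\prod\mathbb P(f\ge0\text{ on }U_i)$. This follows from Slepian's inequality [14].

## 2. The Gaussian measure on the cones

The *chart function* of $f\in V_d$ is
$$F(u)=f(1,u/\sqrt d)=\sum_{\alpha\in\mathbb N^n,\ |\alpha|\le d}\xi_\alpha c_\alpha u^\alpha .$$
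Under $\gamma$ the $\xi_\alpha$ are independent standard Gaussians. We have $c_\alpha\le(\alpha!)^{-1/2}$, and $c_\alpha\asymp1$ for fixed $\alpha$. At the point $x\in S^n$ corresponding to $u$,
$$f(x)=x_0^dF(u)=(1+u\cdot u/d)^{-d/2}F(u).$$
The sphere is covered by $O(d^{n/2})$ rotated copies of the cap $\{|u|\le1/2\}$.

The form $y\mapsto(x\cdot y)^d$ represents evaluation at $x$. Averaging over $x\in S^n$ and using $\int x_0^d\asymp d^{-n/2}$ gives
$$\langle f,\mathbf 1\rangle=\|\mathbf 1\|^2\int_{S^n}f,\qquad \|\mathbf 1\|^2\asymp d^{n/2}.$$
Suppose that $|f|\le H$ on $S^n$ for all $f$ in a Borel set $\mathcal G$, and that $0\le t\le H$. Then
$$\gamma(\mathcal G+t\mathbf 1)=\int_{\mathcal G}e^{-t\langle f,\mathbf 1\rangle-t^2\|\mathbf 1\|^2/2}\,d\gamma\ \ge\ e^{-O(tHd^{n/2})}\gamma(\mathcal G).\tag{1}$$
This plays the role of the tube estimate in [1].

**Lemma 2.** *We have $-\log\gamma(\mathcal P_d)\asymp d^{n/2}$. If $\mathcal K\in\{\mathcal P_d,\Sigma_d\}$ satisfies $-\log\gamma(\mathcal K)\lesssim d^{n/2}$, then every moment of $\sup_{\mathbb B(0,2)}|F|$ under $\gamma(\cdot\mid\mathcal K)$ is bounded.*

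*Proof.* For a small constant $\kappa$, the event
$$\xi_0\ge1\ge\sum_{\alpha\ne0}|\xi_\alpha|c_\alpha\kappa^{|\alpha|}$$
has probability $\gtrsim1$. It implies $F\ge0$ on $|u|\le\kappa$. The covariance $(x\cdot y)^d$ is nonnegative, so (S) gives $-\log\gamma(\mathcal P_d)\lesssim d^{n/2}$.

By invariance, $\mathbb E(f\mid\mathcal K)=m\mathbf 1$ for some $m\ge0$. Jensen's inequality gives $e^{tm\|\mathbf 1\|}\le e^{t^2/2}/\gamma(\mathcal K)$ for all $t$. Hence
$$m^2\|\mathbf 1\|^2\le-2\log\gamma(\mathcal K).\tag{2}$$
So $m\lesssim1$, and the conditional mean of $F$ is bounded on $\mathbb B(0,2)$. The moment bounds follow from (BL), applied to each $\xi_\alpha$, and from $\sum2^{|\alpha|}(\alpha!)^{-1/2}<\infty$.

Finally take $\mathcal K=\mathcal P_d$. Given the other coefficients, $\xi_0$ is a standard Gaussian conditioned on a half-line contained in $[0,\infty)$. Thus $m\ge\sqrt{2/\pi}$, and (2) gives $-\log\gamma(\mathcal P_d)\gtrsim d^{n/2}$. ∎

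Let $\mathcal F_n$ be the set of nonnegative holomorphic functions on $\mathbb B(0,1)\subset\mathbb C^n$ with $|F|\le1$. It is compact for locally uniform convergence. Let $\mathcal Q_n$ be the space of real polynomials of degree at most 4, with Lebesgue measure on the coefficients. For a Borel set $\mathcal E$ of holomorphic functions put
$$\operatorname{vol}\mathcal E=\sup_{F_0}\operatorname{Leb}\{P\in\mathcal Q_n:F_0+P\in\mathcal E\}.$$
This set function is subadditive.

**Lemma 3.** *Let $Q=\dim\mathcal Q_n$. For $H\ge1$ and Borel $\mathcal E\subset\mathcal F_n$,*
$$\gamma(F/H\in\mathcal E\mid\mathcal P_d)\lesssim H^{2Q}\operatorname{vol}\mathcal E.$$

*Proof.* Condition on the $\xi_\alpha$ with $|\alpha|\ge5$. The remaining vector $\xi\in\mathbb R^Q$ is a standard Gaussian conditioned on a set $Z$ that is stable under adding nonnegative elements of $\mathcal Q_n$ to $F$. These elements form a cone with nonempty interior.

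So if $\xi\in Z$ and $|\xi|\lesssim H$, then $Z$ contains a fixed proportion of the ball of radius $1/H$ about $\xi$. The Gaussian density varies by a bounded factor on this ball. Hence the conditional density at $\xi$ is $O(H^Q)$. The vectors $\xi$ with $F/H\in\mathcal E$ satisfy $|\xi|\lesssim H$ and fill Lebesgue measure $O(H^Q\operatorname{vol}\mathcal E)$. ∎

## 3. Low-degree approximation by sums of squares

Fix $\varepsilon\in(0,1)$. Let $0<\rho\le1$ and $\Lambda\ge2$. Call $F$ **$(\rho,\Lambda)$-good** at a real point $z$ if, for every $\delta\in(0,1)$, there is a holomorphic map
$$g:\mathbb B(z,\delta^\varepsilon\rho/\Lambda)\to\mathbb C^m,\qquad m\le\Lambda,\quad |g|\le\Lambda,$$
with $\big|F-|g|^2\big|\le\Lambda\delta$ at real points. We say *$\rho$-good* when $\Lambda$ is bounded.

Being $\rho$-good is preserved by adding, or multiplying by, the square of a bounded holomorphic function. It is preserved by bounded holomorphic substitutions on balls of fixed size. If $u\mapsto F(z+su)/\mu$ is $\rho$-good at 0, with $0<s\le1$ and $0<\mu\lesssim1$, then $F$ is $s\rho$-good at $z$.

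**Theorem 4.** *Let $\beta_2=36$ and $\beta_n=32$ for $n\ge3$. There is $\Lambda=\Lambda(n,\varepsilon)$ such that, for all $\rho\in(0,1]$, the set*
$$\mathcal B_n(\rho)=\{F\in\mathcal F_n:\ F\text{ fails to be }(\rho,\Lambda)\text{-good at some real }z,\ |z|\le1/2\}$$
*satisfies $\operatorname{vol}\mathcal B_n(\rho)\lesssim\rho^{\beta_n}$.*

By Montel's theorem $\mathcal B_n(\rho)$ is open in $\mathcal F_n$, hence Borel. We prove Theorem 4 in Sections 4 and 5. Here we deduce parts (a) and (c) of Theorem 1.

**Lemma 5.** *Fix $\eta\in(0,1/10)$ and $L>0$, and put $\ell=d^{-1+\eta}$. Let $f\in V_d$. Suppose that every cap of radius $\ell$ carries a smooth vector-valued function $g$ with*
$$\big|f-|g|^2\big|\le d^{-L},\qquad|\nabla^jg|\lesssim_j d\,\ell^{-j}\quad(j\ge0).$$
*Then, for large $d$,*
$$f=\sigma^{d/2-k}\sum_iq_i^2+e,\qquad \deg q_i=k\le d^{1-\eta/2},\qquad\sup_{S^n}|e|\le2d^{-L}.$$

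*Proof.* Choose $O(\ell^{-n})$ smooth functions $\chi_i$, each supported in such a cap, with $|\nabla^j\chi_i|\lesssim_j\ell^{-j}$ and $\sum_i(\chi_i(x)^2+\chi_i(-x)^2)=1$. Put
$$G_i(x)=(\chi_ig_i)(x)+(-1)^{d/2}(\chi_ig_i)(-x).$$
Then $\big|f-\sum|G_i|^2\big|\le d^{-L}$.

Let $k$ be the largest integer at most $d^{1-\eta/2}$ with the parity of $d/2$. Project $G_i$ onto the spherical harmonics of degree at most $k$. By parity, the projection is the restriction of a vector of forms of degree $k$. For every large $j$, the uniform error is
$$\lesssim_j k^{n-2j}\sup|\Delta^jG_i|\lesssim_j d^{n+1-\eta j}.$$
Taking $j$ large proves the lemma. ∎

**Lemma 6.** *If $d$ is large and $e\in V_d$ satisfies $\sup_{S^n}|e|\le d^{-2n-1}$, then $\mathbf 1+e\in\Sigma_d$.*

*Proof.* For even $k\le d$ let $\phi_k=\operatorname{Re}(x_0+ix_1)^k$. Both $\sigma^{k/2}-(x_0^2+x_1^2)^{k/2}$ and $(x_0^2+x_1^2)^{k/2}\pm\phi_k$ are sums of squares, the latter by (H). Thus $1\pm\phi_k$ and its rotations are restrictions of elements of $\Sigma_d$.

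Let $Y_k$ be the space of spherical harmonics of degree $k$. By Schur's lemma, the component of $e$ in $Y_k$ is
$$\frac{\dim Y_k}{\|\phi_k\|_{L^2}^2}\int_{O(n+1)}\langle e,\phi_k\circ R\rangle_{L^2}\ \phi_k\circ R\ dR.$$
Here $\dim Y_k\lesssim d^{n-1}$ and $\|\phi_k\|_{L^2}^2\gtrsim d^{-(n-1)/2}$. So $e$ is a superposition of functions $\pm\phi_k\circ R$ with total mass $O(d^{2n}\sup|e|)$. This mass is at most 1 for large $d$. ∎

**Proof of Theorem 1(a).** Fix a small $\eta>0$ and put
$$H=d^\eta,\quad\rho=d^{-1/2+3\eta},\quad L=3n+22,\quad\varepsilon=\frac{\eta}{L+1},\quad t=d^{-n-20}.$$
Let $\mathcal G$ be the set of $f\in\mathcal P_d$ such that $F/H\in\mathcal F_n\setminus\mathcal B_n(\rho)$ in each of the $O(d^{n/2})$ rotated charts. Lemmas 2 and 3 and Theorem 4 give
$$1-\gamma(\mathcal G\mid\mathcal P_d)\lesssim d^{n/2}H^{2Q}\rho^{\beta_n}+d^{-20}.$$

For $f\in\mathcal G$, use goodness with $\delta=d^{-L-1}$ and multiply $g$ by $\sqrt H(1+u\cdot u/d)^{-d/4}$. The balls have radius $\gtrsim d^{-1+2\eta}$ on the sphere. By Cauchy's estimates, Lemma 5 applies. Lemma 6 then gives $f+t\mathbf 1\in\Sigma_d$.

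By (1), $\gamma(\Sigma_d)\ge(1-O(d^{-20}))\gamma(\mathcal G)$. Since $\eta$ is arbitrary, $1-p_{n,d}\le d^{(n-\beta_n)/2+o(1)}$. ∎

**Proof of Theorem 1(c).** Keep these parameters. Now let $\mathcal G$ consist of all $f\in\mathcal P_d$ with $F/H\in\mathcal F_n$ in each chart. By Lemma 2, $\gamma(\mathcal G\mid\mathcal P_d)\ge1/2$.

For $f\in\mathcal G$, each chart function $F_1$ of $f+H\rho^2\mathbf 1$ satisfies $F_1\ge H\rho^2$ and $|F_1|\lesssim H$. Nonnegativity gives $|\nabla F_1(z)|^2\lesssim HF_1(z)$ for real $|z|\le1/2$. Hence $|F_1-F_1(z)|\le F_1(z)/2$ on a complex ball of radius $\gtrsim\rho$ about $z$, and $F_1$ has a holomorphic square root there.

Lemmas 5 and 6 give $\mathcal G+2H\rho^2\mathbf 1\subset\Sigma_d$. By (1), $p_{n,d}\ge\frac12\exp(-O(d^{n/2-1+8\eta}))$. The other assertion is in Lemma 2. ∎

## 4. Quartics depending on one parameter

Call
$$W(X,y)=X^4+a(y)X^2+2b(y)X+c(y)$$
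*admissible* if its coefficients are holomorphic on a disc about 0 and $W\ge0$ for all real $X$ and all real $y$ in that disc. Put $\Gamma=a^2+c$. Evaluating at $X=0$ and $X=\pm\Gamma^{1/4}$ gives, for real $y$,
$$0\le c\le\Gamma,\qquad|a|\le\Gamma^{1/2},\qquad|b|\le\tfrac32\Gamma^{3/4}.\tag{3}$$

Call $W$ **uniformly $(\rho,\Lambda)$-good** if, for every $\delta\in(0,1)$, there are holomorphic maps $g_0,g_1,g_2$ on $|y|<\delta^\varepsilon\rho/\Lambda$, with at most $\Lambda$ components and bounded by $\Lambda$, such that
$$\big|W-|g_0+g_1X+g_2X^2|^2\big|\le\Lambda\delta(1+X^2)\tag{4}$$
at real points.

**Proposition 7.** *Let $W$ be admissible, with coefficients bounded on the unit disc and $\max_{l\le4}|\Gamma^{(l)}(0)|\gtrsim1$. There is $\Lambda$, depending only on these bounds and on $\varepsilon$, such that for each $\rho\in(0,1]$ one of the following holds.*

*(i) $W$ is uniformly $(\rho,\Lambda)$-good.*

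*(ii) For some real $|y_*|\le1/2$, we have $W\le\Lambda\rho^8$ whenever $|X|,|y-y_*|<\rho^2/2$.*

### 4.1. Gram intervals

For real $\lambda$ put $A=a-2\lambda$ and $B=c-\lambda^2$. Then
$$W=(X^2+\lambda)^2+AX^2+2bX+B.\tag{5}$$
Define
$$M=\begin{pmatrix}A&b\\b&B\end{pmatrix},\qquad D=\det M,\qquad T=B+\lambda A=-\tfrac12\partial_\lambda D,$$
and let $I_W(y)=\{\lambda:M\succeq0\}$.

The least eigenvalue of $M$ is concave in $\lambda$, so $I_W(y)$ is a compact interval. It is nonempty, because $W(\cdot,y)$ is the squared modulus of a monic complex quadratic whose linear coefficient is imaginary.

If the interval is nondegenerate, then $M\succ0$ in its interior and $D=0$ at its ends. Since $D$ is a cubic in $\lambda$ with leading coefficient 2, its roots satisfy $\lambda_1<\lambda_2\le\lambda_3$, and $I_W=[\lambda_1,\lambda_2]$. Consequently,
$$T\ge0\text{ at the upper end},\qquad T<0\text{ and }\lambda<0\text{ at the lower end}.\tag{6}$$
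The last inequality uses $A,B\ge0$.

Adding $\tau(1+X^2)$ to $W$ adds $\tau$ times the identity to $M$, and makes the interval nondegenerate if $\tau>0$. Letting $\tau\downarrow0$ shows that the roots of $D$ are always real and that $I_W=[\lambda_1,\lambda_2]$ always holds.

**Lemma 8.** *Let $M(y)$ be a bounded holomorphic symmetric matrix of size at most 2 on a fixed disc, positive semidefinite at real points. For each even $N$ there is a matrix polynomial $G$, of bounded size, degree and coefficients, with $M-G^{\mathsf T}G=O(|y|^N)$ near 0.*

*Proof.* Take the Taylor polynomial of degree $N-1$ and add a large multiple of $y^N$ times the identity. The result is positive semidefinite on $\mathbb R$, so (M) applies. The factor $G$ has degree at most $N/2$ and is bounded on $[-1,1]$. An orthogonal transformation bounds its number of nonzero rows. ∎

Take $N\ge1/\varepsilon$. Lemma 8 shows that every $F\in\mathcal F_1$ is 1-good on $[-1/2,1/2]$. By (5), it also reduces (4) to finding a bounded holomorphic selection $\lambda(y)$ of the Gram intervals of a slight perturbation of $W$.

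### 4.2. Alternation

Let $W_i\to W_0$ be admissible quartics whose coefficients converge uniformly on $|y|<2$. Assume that $I_{W_0}(y)$ is nondegenerate for $0<|y|\le1$. Fix a family
$$\mathcal H=\lambda^0+w\cdot\mathbb R[y]_{\le K},$$
where $\lambda^0,w$ are holomorphic near $[-1,1]$ and $w>0$ on $[-1,1]$. Call $\lambda\in\mathcal H$ *feasible* for $W$ if $\lambda(y)\in I_W(y)$ on $[-1,1]$. Feasible elements are bounded, since $\lambda^2\le c$. Assume that $W_0$ has one.

Let $\tau_i\ge0$ be least such that some $\lambda^{(i)}\in\mathcal H$ is feasible for $W_i+\tau_i(1+X^2)$. Then $\tau_i\to0$. Write $A_i,B_i,D_i,T_i$ for the corresponding functions of $y$.

**Lemma 9.** *Suppose that all $\tau_i>0$. For each $i$ there are $K+2$ increasing points of $[-1,1]$ at which $\lambda^{(i)}$ is alternately the upper and the lower end of the Gram interval of $W_i+\tau_i(1+X^2)$, starting with either.*

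*Pass to a subsequence along which these points converge and $\lambda^{(i)}\to\lambda_\infty$. Let $k$ be the number of points tending to 0. Then:*

*(A) $\operatorname{ord}D_\infty\ge2k$ and $\operatorname{ord}T_\infty\ge k-1$.*

*(B) If $\lambda^*\ne\lambda_\infty$ is feasible for $W_0$, then $\operatorname{ord}(\lambda^*-\lambda_\infty)\le k-1$. If equality holds and the coefficient of $y^{k-1}$ is positive, then the last of the $k$ points is an upper point.*

*Proof.* Consider the points where the least eigenvalue of the matrix of $W_i$ at $\lambda^{(i)}(y)$ equals $-\tau_i$. At each of them, $\lambda^{(i)}(y)$ lies strictly above or strictly below $I_{W_i}(y)$. This gives two disjoint compact sets, the upper and the lower points.

If there were no $K+2$ alternating points, some polynomial $h$ of degree at most $K$ would be negative on the upper set and positive on the lower set. By concavity, replacing $\lambda^{(i)}$ by $\lambda^{(i)}+twh$ with small $t>0$ would lower $\tau_i$. This proves the first assertion.

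The function $D_i$ is nonnegative on $[-1,1]$, so each of the $k$ points is a multiple zero. By (6), $T_i$ plus a sufficiently small positive constant changes sign between consecutive points. Hurwitz's theorem gives (A).

A nonzero limit of upper points is an upper point for $\lambda_\infty$ and $W_0$, because positive definiteness is an open condition. The same holds for lower points. Since the intervals are nondegenerate away from 0, the $K+2-k$ nonzero limits are distinct. At these limits $\lambda^*-\lambda_\infty$ is $\le0$ at upper points and $\ge0$ at lower points.

A polynomial of degree at most $m$ whose signs alternate weakly at $m+2$ points is zero, as its divided difference shows. If $\lambda^*-\lambda_\infty=wy^kh$, then $\deg h\le K-k$ and $h$ alternates weakly at the nonzero limits. So $h=0$, a contradiction.

Finally suppose that $\lambda^*-\lambda_\infty=wy^{k-1}h$ with $h(0)>0$, and that the last of the $k$ points is lower. Then $h$ alternates weakly at the nonzero limits together with 0. These are $K-k+3$ points and $\deg h\le K-k+1$, again a contradiction. ∎

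### 4.3. Non-circular models

**Lemma 10.** *Let $q$ be admissible and of one of the following types.*

* *Type 0: $q$ has constant coefficients and $q\ne X^4$.*
* *Type 1: $q=X^4+2\alpha yX^2+y^2$, with $0\le\alpha\le1$.*
* *Type 2: $q$ is a binary quartic form, not equal to $(X^2+\beta y^2)^2$ for any $\beta\ge0$.*

*For each even $N\ge2$ there is a nonnegative polynomial $Z=Z_1(y)X^2+Z_0(y)$, divisible by $y^N$, with the following property. For every admissible $W$ sufficiently close to $q$ on $|y|<2$, the intervals $I_{W+Z}$ have a bounded holomorphic selection on a fixed disc about 0.*

*Proof.* **Type 0.** A triple root of $D$ forces $a^2+12c=0$, and then $q=X^4$. So $\lambda_1$ or $\lambda_3$ is a simple root for $q$. Accordingly, $\lambda_1$ or $(\lambda_1+\lambda_2)/2$ is holomorphic in the coefficients. Take $Z=0$.

For the other types we choose $Z$ and $\mathcal H$, and show that $W+Z$ has a feasible element for all $W$ near $q$. If not, Lemma 9 applies with $W_0=q+Z$. In each case we contradict (B) by finding a feasible $\lambda^*\ne\lambda_\infty$ with $\operatorname{ord}(\lambda^*-\lambda_\infty)\ge k$.

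**Type 1 with $\alpha<1$.** Take $Z=0$ and $\mathcal H=\mathbb R[y]_{\le4}$. The Gram interval is $[-|y|,\alpha y]$. Write $\lambda_\infty=\alpha y-P$. Then $P\ge0$ and $P(0)=0$. Also $A_\infty=2P$ and $\operatorname{ord}B_\infty=2$.

If $P\ne0$, its order is some $j\ge2$, and (A) gives $2k\le j+2\le2j$. Take $\lambda^*=\alpha y$. If $P=0$, then $T_\infty=B_\infty$, so $k\le3$. Take $\lambda^*=\alpha y-(1-\alpha)y^4$.

**Type 1 with $\alpha=1$.** Take $Z=2y^NX^2$ and $\mathcal H=\mathbb R[y]_{\le N+3}$. The Gram interval is $[-y,y]$ for $y\ge0$ and $[y,y+y^N]$ for $y\le0$. Write $\lambda_\infty=y-P$, so that
$$A_\infty=2(y^N+P),\qquad B_\infty=P(2y-P).$$
If $P\ne0$, feasibility forces its order $j$ to be odd and at least $N+1$. Then $2k\le N+j+1\le2j$, and we take $\lambda^*=y$. If $P=0$, then $T_\infty=2y^{N+1}$, so $k\le N+2$. Take $\lambda^*=y-y^{N+3}$.

**Type 2.** Let $\mu_1(t)\le\mu_2(t)\le\mu_3(t)$ be the roots of $D$ for $q(X,1)+t(1+X^2)$.

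First, $\mu_3(0)$ is simple. A triple root is excluded as in Type 0. If $\mu_1<\mu_2=\mu_3$, then $M$ is positive definite just below $\mu_2$ and negative definite just above it. So $M(\mu_2)=0$ and $q(X,1)=(X^2+\mu_2)^2$. The remaining root is then $-\mu_2$, so $\mu_2>0$. This is excluded.

Thus $\mu_3$, $\mu_1+\mu_2$ and $(\mu_2-\mu_1)^2$ are holomorphic near $t=0$. The last is positive for $t>0$, so it equals $t^m$ times a positive unit, for some $m\ge0$.

Take $Z=\kappa y^{2N}(y^2X^2+y^4)$ with $\kappa>0$ small. The roots for $W_0$ are $\lambda_l=y^2\mu_l(\kappa y^{2N})$. They are holomorphic near $[-1,1]$, and
$$\lambda_2-\lambda_1=y^Jw,\qquad J=2+Nm\text{ even},\qquad w>0.$$
Take $\mathcal H=\lambda_1+w\,\mathbb R[y]_{\le J+4}$. Its feasible elements are $\lambda_1+wy^JP$, with $\deg P\le4$ and $0\le P\le1$ on $[-1,1]$. If $P$ corresponds to $\lambda_\infty$, then
$$\operatorname{ord}D_\infty=2J+2+\operatorname{ord}\big(P(1-P)\big).$$

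Suppose that $P$ is not constant, and let $j=\operatorname{ord}(P-P(0))$. Either $0<P(0)<1$, or $P(1-P)$ has order $j\ge2$. In both cases $\operatorname{ord}(P(1-P))\le2j-2$, so $k\le J+j$. Take $P^*=P(0)$.

Suppose that $P$ is constant. If $0<P<1$, then $k\le J+1$. If $P\in\{0,1\}$, then $\operatorname{ord}T_\infty=J+2$, so $k\le J+3$. Take $P^*=P\pm y^4/2$, with a sign that makes it feasible. ∎

### 4.4. The circular model

**Lemma 11.** *In the setting of §4.2, let $W_0=(X^2+y^2)^2$ and $\mathcal H=\mathbb R[y]_{\le K}$, with $K\ge6$ even. Suppose that $\eta_i,r_i\to0$ and*
$$|a_i'''|+|b_i^{(4)}|+|c_i^{(5)}|\lesssim\eta_i\ \text{ on }|y|<2,\qquad c_i\lesssim r_i^4+y^4\ \text{ on }[-1,1].$$
*Then, along a subsequence, either $\tau_i\lesssim r_i^K$, or there are real $y_i^*\to0$ such that $W_i\lesssim\eta_i^4$ for $|X|,|y-y_i^*|\le\eta_i$.*

*Proof.* We may assume that all $\tau_i>0$, and apply Lemma 9. The limiting Gram interval is $[-y^2,y^2]$. So $\lambda_\infty=y^2(1-P)$ with $0\le P\le2$, and
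$$A_\infty=2y^2P,\qquad B_\infty=y^4P(2-P),\qquad D_\infty=A_\infty B_\infty.$$

**Case 1: $P(0)>0$.** If $P-P(0)$ has finite order $j$, then (A) gives $k\le j+2$ as above, and $P^*=P(0)$ contradicts (B). If $P$ is constant, then $k\le5$, and one of $P^*=P\pm y^4$ contradicts (B). So this case does not occur.

**Case 2: $P\equiv0$.** For large $i$ we have $(\lambda^{(i)})''\ge1$ on $[-1,1]$. So the set where $\lambda^{(i)}<0$ is an interval $U$ shrinking to 0. By (6) it contains all $K/2+1$ lower points, and hence at least $K$ zeros of $T_i$, counted with multiplicity. Therefore $|T_i|\lesssim|U|^K$ on $\overline U$. At an end of $U$ we have $T_i=c_i+\tau_i\ge\tau_i$.

Put $s=r_i+\tau_i^{1/4}$. Since $(\lambda^{(i)})^2\le c_i+\tau_i$, we have $|\lambda^{(i)}|\lesssim s^2$ on $[-s,s]$. Thus $\lambda^{(i)}(0)=O(s^2)$ and $(\lambda^{(i)})'(0)=O(s)$, which gives $|U|\lesssim s$. So $\tau_i\lesssim r_i^K+\tau_i^{K/4}$, and hence $\tau_i\lesssim r_i^K$.

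**Case 3: $y^2P=\beta y^j+\cdots$, with $\beta>0$ and $j\ge4$ even.** Here $\operatorname{ord}D_\infty=2j+2$. By (A), and by (B) with $\lambda^*=y^2$, we have $k=j+1$. Moreover the points $y_1<\dots<y_k$ tending to 0 begin and end with upper points.

The functions $\lambda^{(i)},A_i,B_i,D_i$ have exactly $2,\ j,\ j+2,\ 2j+2$ complex zeros tending to 0. Those of $D_i$ are the $y_l$, each double. Those of $\lambda^{(i)}$ are real and distinct by (6). Call them $y_i^*\pm t_i$. Let $\theta_i\to0$ be the largest distance from $y_i^*$ to any of these zeros of the four functions.

Suppose that $\theta_i\lesssim\eta_i$ along a subsequence. On $|y-y_i^*|\le\eta_i$ we then have $|\lambda^{(i)}|\lesssim\eta_i^2$ and $A_i,B_i\lesssim\eta_i^4$. By (5) and $b_i^2\le A_iB_i$, the second alternative holds. It remains to exclude $\eta_i/\theta_i\to0$.

Assume that $\eta_i/\theta_i\to0$, and substitute $y=y_i^*+\theta_iv$. Along a subsequence, locally uniformly in $v\in\mathbb C$,
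$$\frac{\lambda^{(i)}}{\theta_i^2}\to\hat\lambda=v^2-t^2,\quad\frac{A_i}{2\beta\theta_i^j}\to\hat A,\quad\frac{B_i}{2\beta\theta_i^{j+2}}\to\hat B,\quad\frac{D_i}{4\beta^2\theta_i^{2j+2}}\to\hat\Pi^2.$$
Here $t$ is real, and $\hat A,\hat B,\hat\Pi$ are real monic polynomials of degrees $j,\ j+2,\ j+1$. By the choice of $\theta_i$, one of $\hat\lambda,\hat A,\hat B,\hat\Pi$ has a zero of modulus 1. Since $b_i^2=A_iB_i-D_i$, we may also assume that $b_i/(2\beta\theta_i^{j+1})\to\hat b$.

Put $\hat e=\hat B-\hat\lambda\hat A$ and $\hat T=\hat B+\hat\lambda\hat A$. We have the identity
$$B_i-\lambda^{(i)}A_i=E_i+\tfrac14A_i^2,\qquad E_i=c_i+\tau_i-\tfrac14(a_i+\tau_i)^2.$$
Since $A_i^2/\theta_i^{j+2}\to0$, it follows that $\hat e=\lim E_i/(2\beta\theta_i^{j+2})$.

Because $j\ge4$, the hypotheses and Cauchy's estimates give $E_i^{(j+1)}=O(\eta_i)$ and $b_i^{(j)}=O(\eta_i)$ near 0. After rescaling, both derivatives are $O(\eta_i/\theta_i)$ and tend to 0. Thus $\deg\hat e\le j$ and $\deg\hat b\le j-1$. So
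$$\hat T^2-4\hat\lambda\hat\Pi^2=\hat e^2+4\hat\lambda\hat b^2\tag{7}$$
has degree at most $2j$. Since $\hat T$ has leading coefficient 2,
$$\hat T/\hat\Pi=2v-t^2/v+O(v^{-3})\qquad(v\to\infty).\tag{8}$$

Let $v_l\in[-1,1]$ correspond to $y_l$, and put $\Pi_i=\prod_l(v-v_l)$ and $\tilde T_i=T_i/(2\beta\theta_i^{j+2})$. By (6) and the alternation pattern, the residues $m_l=\tilde T_i(v_l)/\Pi_i'(v_l)$ are all nonnegative. For every integer $h\ge0$,
$$\sum_lm_lv_l^h\longrightarrow\frac1{2\pi\mathrm i}\oint_{|v|=2}v^h\,\frac{\hat T}{\hat\Pi}\,dv.$$
For $h=0$ the limit is $-t^2$, by (8). Hence $t=0$ and $\sum m_l\to0$. All these integrals therefore vanish, so $\hat T=2v\hat\Pi$.

Now (7) reads $\hat e^2+4v^2\hat b^2=0$, so $\hat e=0$. Thus $\hat B=v^2\hat A$ and $\hat\Pi=v\hat A$.

The lower points $y_2$ and $y_{k-1}$ lie between the two zeros of $\lambda^{(i)}$. Since $t=0$, the points $v_2,\dots,v_{k-1}$ tend to 0. Hence
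$$\hat A=v^{j-2}(v-v_-)(v-v_+),\qquad v_-\le0\le v_+.$$
But $\hat A\ge0$ on $\mathbb R$, so $v_-=v_+=0$. Then $\hat\lambda,\hat A,\hat B,\hat\Pi$ vanish only at 0, which contradicts the choice of $\theta_i$. ∎

### 4.5. Proof of Proposition 7

Suppose that both alternatives fail for $W_i,\rho_i$ with $\Lambda=i$, and let $\delta_i$ witness the failure of (i). Then $\rho_i\to0$, since otherwise (ii) would hold. Also $\delta_i\to0$, since otherwise $g=X^2$ would satisfy (4).

Pass to a subsequence with $W_i\to W_\infty$ locally uniformly. Then $\Gamma_\infty$ has order $2\nu$ for some $\nu\in\{0,1,2\}$. Put
$$W^{[s]}(X,y)=s^{-2\nu}W(s^{\nu/2}X,sy),\qquad 0<s\le1.$$
A representation (4) for $W^{[s]}$ gives one for $W$, with the same bounds, on a disc whose radius is multiplied by $s$.

By (3), $W_\infty^{[s]}$ converges as $s\to0$ to a weighted homogeneous quartic $q\ne X^4$. Rescale $X$ by a constant and, if needed, change the sign of $y$. Then $q$ is a model of Lemma 10, or $q=(X^2+y^2)^2$.

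*Non-circular case.* Fix an even $N\ge1/\varepsilon$ and then a small $s$. Lemma 10 applies to $W_i^{[s]}$ for large $i$. By Lemma 8, $W_i$ is uniformly 1-good, a contradiction. This argument works for every exponent $\varepsilon$.

*Circular case.* Now $\nu=2$. Let $R_i\to0$ be the largest modulus of the four zeros of $\Gamma_i$ that tend to 0. Near 0 we have $\Gamma_i\lesssim(R_i+|y|)^4$. By (3) and Taylor's formula, whenever $R_i\le s_i\to0$, the coefficients of $W_i^{[s_i]}$ converge along a subsequence to polynomials, locally uniformly on $\mathbb C$. If $R_i/s_i\to0$, the limit is $q$.

Suppose first that $R_i\ge\delta_i^{\varepsilon/2}\rho_i$ along a subsequence. Take $s_i=R_i$. The limiting $\Gamma$ has degree 4 and a zero of modulus 1. Being nonnegative, it has order at most 2 at 0. Apply the non-circular case to $W_i^{[R_i]}$, with exponent $\varepsilon/2$. This gives (4) for $W_i$ and $\delta_i$ on a disc of radius $\gtrsim\delta_i^{\varepsilon/2}R_i\ge\delta_i^\varepsilon\rho_i$, a contradiction.

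Otherwise apply Lemma 11 to $W_i^{[\rho_i]}$, with $r_i=\delta_i^{\varepsilon/2}$, with $\eta_i$ a large constant multiple of $\rho_i$, and with $K\ge2/\varepsilon$. Its first alternative gives $\tau_i\lesssim\delta_i$, and then Lemma 8 gives (4) on a disc of radius $\gtrsim\delta_i^\varepsilon\rho_i$. Its second alternative gives (ii) with a bounded constant. Both are contradictions. ∎

## 5. Proof of Theorem 4

### 5.1. Rescaling and splitting

These two operations come from Fefferman and Phong [9].

**Lemma 12.** *Let $m\in\{4,6\}$, $F\in\mathcal F_n$ and $0<\rho\le1$, and let $z$ be real with $|z|\le1/2$. There is $s=2^j\rho\le1$, with $j\ge0$ an integer, such that*
$$F_s(u)=s^{-m}F(z+su/4)$$
*is bounded on $\mathbb B(0,1)$, and either $s=\rho$ or the $(m-2)$-jet of $F_s$ at 0 has norm $\gtrsim1$.*

*Proof.* Choose such an $s$ comparable to the maximum of $\rho$ and the numbers $|\partial^\alpha F(z)|^{1/(m-|\alpha|)}$, $|\alpha|\le m-2$. The terms of $F_s$ of degree at most $m-2$ are bounded, and the jet condition holds. The remainder of order $m$ is bounded by Cauchy's estimates. The homogeneous term of degree $m-1$ is odd, and it is bounded below on the real ball because $F_s\ge0$. Hence it is bounded. ∎

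**Splitting.** Let $G$ be nonnegative and holomorphic on $\mathbb B(0,1)$. Write $u=(u',u_n)$, and suppose that
$$|G|\le\Lambda_0,\qquad\partial_n^2G(0)\ge1/\Lambda_0,\qquad|\partial_nG(0)|\le\kappa_0,\tag{9}$$
where $\kappa_0$ is small in terms of $\Lambda_0$. For $|u'|<\kappa_0$, the function $\partial_nG(u',\cdot)$ has a unique zero $\phi(u')$ in a fixed small disc, and $\phi$ is holomorphic. Taylor's formula gives
$$G(u)=h(u)^2+G^\flat(u')\quad\text{on }\mathbb B(0,\kappa_0),\qquad G^\flat(u')=G(u',\phi(u'))\ge0,\tag{10}$$
with $h$ bounded and holomorphic. Adding a function of $u'$ to $G$ leaves $\phi$ unchanged and adds the same function to $G^\flat$.

### 5.2. Two variables

**Claim.** *If $\Lambda$ is large and $F\in\mathcal B_2(\rho)$, there is $s=2^j\rho\le1$ with the following property. With $r=(\rho/s)^2$, we have $F\lesssim s^6r^4$ on a real rectangle in the unit ball with sides $\asymp s^{3/2}r$ and $\asymp sr$.*

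*Proof.* Let $z$ be a point where $F$ is not good. Lemma 12 with $m=6$ gives a scale $s_1$ and a function $F_1$. If $s_1=\rho$, the claim holds with $s=\rho$.

Otherwise $F_1$ lies in a compact family of nonnegative functions, each of order 0, 2 or 4 at the origin. Functions near a member of order 0 have a holomorphic square root. Functions near a member of order 2 are 1-good at the origin, by (10) and Lemma 8. In either case $F$ would be good at $z$.

Near a member of order 4 we use Weierstrass preparation. After a linear change of variables,
$$F_1=U(x,y)\,W(x-\xi(y),y)\qquad(|x|<2,\ |y|<1).$$
Here $|U|\asymp1$, $U>0$ at real points, and the four zeros in $x$, whose mean is $\xi(y)$, lie in $|x|<1/2$. So $W$ is admissible with bounded coefficients. By compactness, all constants are uniform.

Apply Lemma 12 to a constant multiple of $\Gamma$ at 0, with $m=6$ and with $\rho/s_1$ in place of $\rho$. Call the resulting scale $s_2$, and put $s=s_1s_2$ and
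$$W_2(X,y)=s_2^{-6}W(s_2^{3/2}X,s_2y/4).$$
By (3), the coefficients of $W_2$ are bounded on $(-1,1)$. On the unit disc they differ from their Taylor polynomials of degree 5 by $O(1)$, so they are bounded there too.

If $s=\rho$, alternative (ii) of Proposition 7 holds trivially for $W_2$ with parameter 1. Otherwise the proposition applies to $W_2$ with parameter $\rho/s$.

In alternative (i), undoing the scaling gives the vector
$$s_2^3g_0(4y/s_2)+s_2^{3/2}g_1(4y/s_2)X+g_2(4y/s_2)X^2.$$
It is bounded for $|X|\le3$ and for $y$ in a disc of radius $\gtrsim\delta^\varepsilon\rho/s_1$. Its squared norm is $W+O(\delta)$ at real points. So $F_1$ is $(\rho/s_1)$-good at 0 and $F$ is $\rho$-good at $z$, a contradiction.

Hence (ii) holds. It says that $F_1\lesssim s_2^6r^4$ on a strip of width $\asymp s_2^{3/2}r$ about an arc of $x=\xi(y)$ of length $\asymp s_2r$. The arc has bounded curvature, and $(s_2r)^2\le s_2^{3/2}r$. So the strip contains a rectangle of comparable dimensions. Scaling back by $s_1$ proves the claim, because $s_1s_2^{3/2}\ge s^{3/2}$. ∎

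Fix $s$, and put $w=s^{3/2}r$, $l=sr$ and $\mu=s^6r^4$. Every rectangle in the claim contains a comparable one from a fixed family of $O(w^{-2})$ rectangles: use $O(l/w)$ directions and $O(1/(wl))$ positions for each.

For a given rectangle, the polynomials $P\in\mathcal Q_2$ with $|F_0+P|\lesssim\mu$ on it differ from each other by $O(\mu)$ there. They therefore fill Lebesgue measure
$$\lesssim\prod_{i+j\le4}\frac{\mu}{w^il^j}=\mu^{15}w^{-20}l^{-20}.$$
The scale $s$ thus contributes at most a constant times
$$\mu^{15}w^{-22}l^{-20}=s^{37}r^{18}=s\rho^{36}.$$
Summing over $s=2^j\rho\le1$ gives $\operatorname{vol}\mathcal B_2(\rho)\lesssim\rho^{36}$.

### 5.3. Induction on the number of variables

Let $n\ge3$, and put
$$\omega_n=\sum_{|\alpha|\le4}(4-|\alpha|)=\binom{n+4}3.$$
We choose a small constant $\kappa$ and then a large $\Lambda$.

Suppose that $F\in\mathcal F_n$ is not good at $z$. Lemma 12 with $m=4$ gives $s$ and $F_s$. Let $z_0$ be a nearest point to $z$ in the grid $\kappa s\mathbb Z^n$, and put
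$$G(u)=s^{-4}F(z_0+su/8).$$
This function is bounded on $\mathbb B(0,1)$, independently of $\kappa$.

Suppose that $s>\rho$. Then $F_s(0)\le\kappa$, since otherwise a square root would make $F$ good at $z$. Nonnegativity gives $|\nabla F_s(0)|\lesssim\sqrt\kappa$, and the eigenvalues of the Hessian are at least $-O(\sqrt\kappa)$. The 2-jet has norm $\gtrsim1$, so some diagonal entry of the Hessian is $\gtrsim1$.

For small $\kappa$, and after permuting coordinates, $G$ therefore satisfies (9) with $\Lambda_0$ independent of $\kappa$. Also $z$ corresponds to a point of $\mathbb B(0,\kappa_0/4)$. By (10), if $\Lambda$ is large enough,
$$G^\flat(\kappa_0\,\cdot)/\Lambda_0\in\mathcal B_{n-1}(\rho/s).\tag{11}$$

Now let $G$ vary in a coset of $\mathcal Q_n$. The coefficients of the monomials involving $u_n$ range over a bounded set. Once they are fixed, the remaining polynomial in $\mathcal Q_{n-1}$ is simply added to $G^\flat$. By Fubini's theorem and induction, the set of $G$ satisfying (9) and (11) has $\operatorname{vol}\lesssim(\rho/s)^{\beta_{n-1}}$. When $s=\rho$, boundedness of $G$ alone gives this estimate.

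The map $F\mapsto G$ multiplies Lebesgue measure on $\mathcal Q_n$ by a constant times $s^{-\omega_n}$. There are $O(s^{-n})$ grid points. Hence
$$\operatorname{vol}\mathcal B_n(\rho)\lesssim\sum_{s=2^j\rho\le1}s^{\omega_n-n}(\rho/s)^{\beta_{n-1}}.$$
For $n=3$ we have $\omega_3-3=32<36=\beta_2$. For $n\ge4$ we have $\omega_n-n\ge52>32=\beta_{n-1}$. In both cases the sum is $O(\rho^{32})$. This proves Theorem 4. ∎

## 6. Proof of Theorem 1(b)

Let $n\ge3$ and write $u=(y,w)\in\mathbb R^3\times\mathbb R^{n-3}$. By (H) and a small perturbation, there is a quartic polynomial $q(y)\asymp1+|y|^4$ that is not a sum of squares.

Let $\vartheta>0$ be its distance from the cone of sums of squares of polynomials of degree at most 2, in the supremum norm on $|y|\le1$. For $t\ge0$, the distance of $q-t$ from that cone is also at least $\vartheta$. Put $r=\kappa d^{-1/2}$, where $\kappa$ is a small constant.

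### 6.1. A local obstruction

Quartics that are not sums of squares also give the degree lower bounds in [15]. We need the following local version.

**Lemma 13.** *Given $\Lambda$, the following holds for small $\kappa$. There is no $f\in\Sigma_d$ and $t\ge0$ such that*

1. *$f\le2d$ on $S^n$;*
2. *$F(y,0)\le\Lambda(d^{-2}+|y|^4)$ for $|y|\le1/10$;*
3. *$|r^{-4}F(ry,0)-q(y)+t|\le\vartheta/2$ for $|y|\le1$.*

*Proof.* Suppose that $f=|g|^2$, where $g$ is a vector of forms of degree $d/2$. For a unit vector $v\in\mathbb R^3$ put $G(\theta)=g(\cos\theta,v\sin\theta,0)$. Conditions 1 and 2 give
$$|G(\theta)|\lesssim d^{-1}(1+d|\sin\theta|)^3.$$
So $G(\theta)\big(\sin(d\theta)/(d\sin\theta)\big)^3$ is a trigonometric polynomial of degree at most $4d$ that is $O(1/d)$ on $\mathbb R$. By Bernstein's inequality it is $O(1/d)$ for complex $|\theta|\le1/d$. It follows that $|g(1,\zeta v,0)|\lesssim1/d$ for complex $|\zeta|\le1/(2d)$.

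By Cauchy's estimates, $g(1,\kappa y/d,0)$ differs from its Taylor polynomial of degree 2 by $O(\kappa^3/d)=O(\kappa r^2)$ on $|y|\le1$. Its squared norm is $F(ry,0)$, which is $O(r^4)$ by condition 3. Thus $r^{-4}F(ry,0)$ is within $O(\kappa)$ of a sum of squares of quadratics. For small $\kappa$ this contradicts condition 3. ∎

### 6.2. Inserting an obstruction

By Theorem 1(c), Lemma 2 applies to $\Sigma_d$. So for a large constant $H$, the compact set
$$\Sigma^H=\{f\in\Sigma_d:\ |F|\le H\text{ on }\mathbb B(0,2),\ \ f\le d\text{ on }S^n\}$$
has measure at least $\gamma(\Sigma_d)/2$.

Give each $y_i$ weight 1 and each $w_i$ weight 2. Let $\mathcal D$ be the box of polynomials $P=\sum_{|\alpha|\le6}P_\alpha u^\alpha$ with
$$|P_\alpha|\le\epsilon_0\,r^{\max(4-\operatorname{wt}\alpha,\,0)}.$$
Put $\Omega(u)=r^4+|y|^4+|w|^2$. Then $|P|\lesssim\epsilon_0\Omega$ on the real unit ball.

Let $F_{>6}$ be the part of $F$ of degree greater than 6. Let $\mathcal A$ be the set of forms $\tilde f$ with chart function
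$$\tilde F=F_{>6}+r^4q(y/r)+|w|^2+\Lambda_1|u|^6+P,\qquad f\in\Sigma^H,\ P\in\mathcal D.$$
We have $|F_{>6}|\lesssim H|u|^7$ for $|u|\le1$. Choose $\epsilon_0$ small and $\Lambda_1$ large. For large $d$ the following then hold, with constants independent of $\kappa$.

* **(I)** $\tilde F\asymp\Omega$ for $|u|\le1$.
* **(II)** $|r^{-4}\tilde F(ry,0)-q(y)|\le\vartheta/4$ for $|y|\le1$.
* **(III)** $\tilde F-F$ has degree 6 and bounded coefficients, and $\tilde F-F\asymp|u|^6$ for $|u|\ge1/2$.

By (I) and (III), $0\le\tilde f\le2d$ on $S^n$. Fix $\kappa$ as in Lemma 13 for the constant in (I). That lemma gives $\mathcal A\subset\mathcal P_d\setminus\Sigma_d$.

The set $\mathcal A$ is the product of a bounded box in the coefficients of degree at most 6 and the projection of $\Sigma^H$ onto the other coefficients. In the volume of the box, the monomials in $y$ contribute $r^{35}$. For each $i$, the monomials $w_i$ and $w_iy_j$ together contribute $r^5$. Therefore
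$$\gamma(\mathcal A)\gtrsim r^{35+5(n-3)}\gamma(\Sigma_d).\tag{12}$$

### 6.3. Rotated copies of $\mathcal A$ rarely overlap

**Lemma 14.** *For $\tilde f\in\mathcal A$, the set of $R\in O(n+1)$ with $\tilde f\circ R\in\mathcal A$ has measure $\lesssim d^{-n/2}r^{3+5(n-3)}$.*

*Proof.* Let $\tilde f$ come from $f\in\Sigma^H$, and suppose that $\tilde f\circ R\in\mathcal A$. Put $o=(1,0,\dots,0)$ and identify antipodal points. We first show that $Ro$ lies in the cap $|u|\le1$.

Suppose not. Then the image under $R$ of the cap $|u|\le1/10$ misses the cap $|u|<1/2$. By (III), $0\le f\le\tilde f$ on this image. By (I) for $\tilde f\circ R$, the sum of squares $f\circ R$ satisfies conditions 1 and 2 of Lemma 13.

Consider $\psi=\tilde f-f=x_0^d(\tilde F-F)$ on the cap of radius $1/d$ about $Ro$. If $Ro$ is at distance at least $d^{-1/4}$ from $o$, then $\psi=o(r^4)$ on this cap. Otherwise (III) gives $|\nabla\log\psi|\lesssim d^{3/4}$ there, while $\psi(Ro)\le\tilde f(Ro)\lesssim r^4$.

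In both cases $\psi=(t+o(1))r^4$ on the cap, for some bounded $t\ge0$. By (II) for $\tilde f\circ R$, the form $f\circ R$ also satisfies condition 3. This contradicts Lemma 13.

So $Ro$ has a chart coordinate $u_0=(y_0,w_0)$ with $|u_0|\le1$. Applying (I) to both $\tilde f$ and $\tilde f\circ R$ gives $\Omega(u_0)\lesssim r^4$. Thus $|y_0|\lesssim r$ and $|w_0|\lesssim r^2$. These positions have probability $\lesssim d^{-n/2}r^{3+2(n-3)}$.

The image under $R$ of $\{(y,0):|y|\le r\}$ lies in an affine 3-plane of the chart, and contains a ball of radius $r/2$ about $u_0$ in that plane. By (I) again, $|w|\lesssim r^2$ on this ball. So the plane makes an angle $O(r)$ with $\{w=0\}$. Given $Ro$, the corresponding tangent 3-plane is uniform in a Grassmannian of dimension $3(n-3)$. The angle condition therefore has probability $\lesssim r^{3(n-3)}$. ∎

By invariance of Haar measure, the bound of Lemma 14 holds for every $h\in V_d$ in place of $\tilde f$. The set of rotations is empty unless $h\in\mathcal P_d\setminus\Sigma_d$. By invariance of $\gamma$ and Fubini's theorem,
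$$\gamma(\mathcal A)=\int\operatorname{Haar}\{R:h\circ R\in\mathcal A\}\,d\gamma(h)\lesssim d^{-n/2}r^{3+5(n-3)}\,\gamma(\mathcal P_d\setminus\Sigma_d).$$
Comparing with (12) gives
$$\frac{1-p_{n,d}}{p_{n,d}}\gtrsim d^{n/2}r^{32}\asymp d^{(n-32)/2}.$$
This is Theorem 1(b). ∎
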